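\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\vol}{\operatorname{vol}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\title{Parallelepipeds and Sums of Linear Transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
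Bukh conjectured a discrete Brunn--Minkowski inequality for the sum $L_1A+\dots+L_kA$ of the images of a finite set $A\subset\Z^d$ under integer matrices. Conlon and Lim \cite{CL1} corrected its hypotheses and proved it for two summands. We prove the corrected conjecture for any number of summands, with an error term of the optimal order $|A|^{1-1/d}$. The main step is an entropy inequality over finite fields. We obtain it by replacing a random vector with a parallelepiped adapted to a flag, following an idea used by O'Neill \cite{ON} for H\"older--Brascamp--Lieb inequalities.
\end{abstract}

\maketitle

\section{Introduction}

For a compact set $\Omega\subset\R^d$ and $d\times d$ matrices $L_1,\dots,L_k$, the Brunn--Minkowski inequality gives
\begin{equation}\label{eq:BM}
\vol(L_1\Omega+\dots+L_k\Omega)\geq\beta\vol(\Omega),\qquad \beta=\Big(\sum_{i=1}^k|\det L_i|^{1/d}\Big)^d.
\end{equation}

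A linear map cannot enlarge a finite set, so it is not clear that determinants should play any role when volume is replaced by cardinality. Nevertheless, Bukh \cite{Bukh} showed that if $\lambda_1,\dots,\lambda_k$ are integers with no common factor, then
\[
|\lambda_1\cdot A+\dots+\lambda_k\cdot A|\geq(|\lambda_1|+\dots+|\lambda_k|)|A|-o(|A|)
\]
for finite $A\subset\Z$. The error was reduced to a constant in \cite{BS} for $k=2$, and in \cite{Sh} for all $k$.

Bukh conjectured an analogue for $L_1,\dots,L_k\in\Mat_d(\Z)$. Conlon and Lim \cite{CL1} found that its hypotheses had to be strengthened to the following two.
\begin{itemize}
\item The matrices are \emph{irreducible} if there are no subspaces $U,U'\subset\Q^d$ with $0<\dim U=\dim U'<d$ and $L_iU\subset U'$ for all $i$.
\item The matrices are \emph{coprime} if there are no $P,Q\in GL_d(\Q)$ with $|\det P\det Q|<1$ and $PL_iQ\in\Mat_d(\Z)$ for all $i$.
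\end{itemize}
The corrected conjecture states that irreducible, coprime matrices satisfy
\begin{equation}\label{eq:conj}
|L_1A+\dots+L_kA|\geq\beta|A|-o(|A|)
\end{equation}
for finite $A\subset\Z^d$. Following Shakan, Conlon and Lim also proposed that the error should be $O(|A|^{1-1/d})$.

After results for $d=2$ in \cite{Mud} and \cite{KP1}, the case $k=2$ of \eqref{eq:conj} was proved in \cite{CL1}, with error $O(|A|^{1-\sigma})$ for a small $\sigma>0$. For general $k$, Lopez Bruch, Jing and Mudgal \cite{LJM} obtained the constant $k^d$ for invertible matrices, and proved \eqref{eq:conj} for even $k$ under further congruence hypotheses. Building on \cite{KP2}, Conlon and Lim \cite{CL2} then found the optimal constant, with error $o(|A|)$, for matrices which commute after multiplication by a common invertible matrix. To our knowledge, \eqref{eq:conj} has remained open for general matrices when $k\geq3$, and the error term $O(|A|^{1-1/d})$ has remained open even when $k=2$.

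In this paper we prove both statements.

\begin{theorem}\label{thm:main}
Let $L_1,\dots,L_k\in\Mat_d(\Z)$ be irreducible and coprime. There exists $C<\infty$, depending only on these matrices, such that every finite $A\subset\R^d$ satisfies
\[
|L_1A+\dots+L_kA|\geq\Big(\sum_{i=1}^k|\det L_i|^{1/d}\Big)^d|A|-C|A|^{1-1/d}.
\]
\end{theorem}

The matrices need not commute, and some may be singular. For each $d$ there are matrices for which both the constant and the exponent are best possible. For other matrices the best constant exceeds $\beta$, as \cite{CL2} shows, and we do not determine it.

The main difficulty occurs modulo a prime $p$ dividing the determinants. Coprimality says that the reduced matrices shrink no subspace of $\F_p^d$, that is, that they have full noncommutative rank \cite{FR}. But every linear combination of them may be singular, and they need not preserve a common flag. The next theorem shows that the condition on subspaces is enough to prevent a loss of entropy. Throughout, $\Ent$ is Shannon entropy with natural logarithms, and random variables take finitely many values.

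\begin{theorem}\label{thm:entropy}
Let $\F$ be a finite field and $L_1,\dots,L_k\in\Mat_n(\F)$. The following are equivalent.

1) $\dim(L_1U+\dots+L_kU)\geq\dim U$ for every subspace $U\subset\F^n$.

2) Whenever $Y$ takes values in $\F^n$ and $(Y_1,W_1),\dots,(Y_k,W_k)$ are independent copies of a pair $(Y,W)$,
\[
\Ent(L_1Y_1+\dots+L_kY_k\mid W_1,\dots,W_k)\geq\Ent(Y\mid W).
\]
\end{theorem}

We prove this in Section 2, using the central idea of O'Neill \cite[Section 2]{ON}, who builds on Demmel and Rusciano \cite{DR}. To test a H\"older--Brascamp--Lieb inequality, he constructs one parallelepiped, adapted to a flag, which has the extremal volume and whose images under all the given maps are small. We attach such a parallelepiped to a random vector. Its flag depends on the vector rather than on the matrices, and this is why no commutativity is needed.

Section 3 recalls a discrete form of \eqref{eq:BM}. In Section 4 we treat sets which are dense in a union of large cubes, by examining their digits one scale at a time. In Section 5 we use Freiman's theorem to reduce to such sets, and so prove Theorem \ref{thm:main}. Section 6 contains an example showing sharpness and an application to sums of dilates.

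We write $[N]=\{0,\dots,N-1\}$. The notation $X\lesssim Y$, or $X=O(Y)$, means that $X\leq CY$ for a constant $C$ independent of the set $A$.

\section{Parallelepipeds and the Entropy of Sums}

Let $Y$ take values in a finite-dimensional vector space $E$ over $\F$, and let $W$ be another random variable. For a subspace $U\subset E$, put
\[
\varphi(U)=\Ent(Y\mid Y\bmod U,\ W).
\]
Then $\varphi$ is nondecreasing, $\varphi(0)=0$, and $\varphi(E)=\Ent(Y\mid W)$.

\begin{defn}
A flag $0=U_0\subsetneq U_1\subsetneq\dots\subsetneq U_r=E$ with real weights $\mu_1,\dots,\mu_r$ is \emph{adapted} to $(Y,W)$ if, for each $s$,
\[
\varphi(U)-\varphi(U_{s-1})\leq\mu_s(\dim U-\dim U_{s-1})\qquad\text{whenever }U_{s-1}\subset U\subset U_s,
\]
with equality for $U=U_s$.
\end{defn}

\begin{lemma}\label{lem:box}
There is an adapted flag with $\mu_1\geq\dots\geq\mu_r\geq0$. For every adapted flag and every linear map $T$ on $E$,
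\begin{equation}\label{eq:box}
\Ent(TY\mid W)\geq\sum_{s=1}^r\mu_s(\dim TU_s-\dim TU_{s-1}),
\end{equation}
with equality when $T$ is the identity.
\end{lemma}

Think of a parallelepiped with sides of length $e^{\mu_s}$ in the directions of $U_s$ transverse to $U_{s-1}$. The right side of \eqref{eq:box} is the expression used in \cite{ON} for the logarithmic size of its image. So this parallelepiped has the same size as $Y$, and none of its images is larger than the corresponding image of $Y$. We first show how this gives Theorem \ref{thm:entropy}.

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
To see that 2) implies 1), take $Y$ uniform on $U$ and $W$ constant.

Assume 1), and take a flag adapted to $(Y,W)$ with $\mu_1\geq\dots\geq\mu_r\geq\mu_{r+1}:=0$. In $(\F^n)^k$, consider the flag formed by the zero subspace and the subspaces
\[
U_s^{\,i}\times U_{s-1}^{\,k-i}\qquad(1\leq s\leq r,\ 1\leq i\leq k),
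\]
ordered first by $s$ and then by $i$. Give step $(s,i)$ the weight $\mu_s$. A subspace lying between the two ends of this step has the form $U_s^{\,i-1}\times U\times U_{s-1}^{\,k-i}$ with $U_{s-1}\subset U\subset U_s$. By independence, the function $\varphi$ of the pair $((Y_i)_i,(W_i)_i)$ is, on a product of subspaces, the sum of the values for the factors. Hence the new flag is adapted to this pair.

Apply \eqref{eq:box} to it with $T(y_1,\dots,y_k)=\sum_iL_iy_i$. Put $n_s=\dim\sum_iL_iU_s$, so that $n_s\geq\dim U_s$. Summation by parts gives
\begin{align*}
\Ent\Big(\sum_iL_iY_i\Bigm|W_1,\dots,W_k\Big)&\geq\sum_s\mu_s(n_s-n_{s-1})=\sum_s(\mu_s-\mu_{s+1})n_s\\
&\geq\sum_s(\mu_s-\mu_{s+1})\dim U_s=\Ent(Y\mid W).\qedhere
\end{align*}
\end{proof}

In \cite{ON} the flag is found by solving a linear program and repeatedly replacing two subspaces by their sum and intersection. Here it is quicker to use the greedy construction of Harder and Narasimhan \cite{HN}, and that replacement enters only through \eqref{eq:super} below. A similar chain of subspaces appears in distributed source coding \cite{Lal}.

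\begin{proof}[Proof of Lemma \ref{lem:box}]
Given $U_{s-1}\neq E$, choose $U_s\supsetneq U_{s-1}$ to maximize
\[
\frac{\varphi(U_s)-\varphi(U_{s-1})}{\dim U_s-\dim U_{s-1}},
\]
and let $\mu_s\geq0$ be the maximum. The resulting flag is adapted. If $\mu_{s+1}>\mu_s$, then $U_{s+1}$ would have given a larger ratio than $U_s$. So the weights are nonincreasing.

For subspaces $U$ and $U'$, the pair $(Y\bmod U,\ Y\bmod U')$ carries the same information as $Y\bmod(U\cap U')$, and each of its entries determines $Y\bmod(U+U')$. Submodularity of entropy therefore gives
\begin{equation}\label{eq:super}
\varphi(U)+\varphi(U')\leq\varphi(U+U')+\varphi(U\cap U').
\end{equation}
Now take any adapted flag and put $R_s=U_s\cap\ker T$. Applying \eqref{eq:super} to $R_s$ and $U_{s-1}$,
\[
\varphi(R_s)-\varphi(R_{s-1})\leq\varphi(R_s+U_{s-1})-\varphi(U_{s-1})\leq\mu_s(\dim R_s-\dim R_{s-1}).
\]
Sum over $s$ and subtract the result from the identity $\varphi(E)=\sum_s\mu_s(\dim U_s-\dim U_{s-1})$. Since $\varphi(E)-\varphi(\ker T)=\Ent(TY\mid W)$, we obtain \eqref{eq:box}. The identity itself is the case of equality.
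\end{proof}

We will use Theorem \ref{thm:entropy} for matrices $L_1,\dots,L_k\in\Mat_n(\Z)$ with the following property:
\begin{equation}\label{eq:A}
\dim(L_1U+\dots+L_kU)\geq\dim U\quad\text{for every prime $p$ and every subspace }U\subset\F_p^n.
\end{equation}
Taking $U=\F_p^n$ for every $p$ shows that \eqref{eq:A} implies $\sum_iL_i\Z^n=\Z^n$.

\begin{lemma}\label{lem:coprime}
If $L_1,\dots,L_k\in\Mat_d(\Z)$ are coprime, then they satisfy \eqref{eq:A}, and so do the matrices $L_i\oplus L_i$.
\end{lemma}

\begin{proof}
Let $U\subset\F_p^d$ and $U'=\sum_iL_iU$, and let $\tilde U,\tilde U'\subset\Z^d$ be their preimages. Write $p^{-1}\tilde U=Q\Z^d$ and $p^{-1}\tilde U'=P^{-1}\Z^d$. Each $PL_iQ$ is integral, and $|\det P\det Q|=p^{\dim U'-\dim U}$. Thus $\dim U'\geq\dim U$.

For $U\subset\F_p^d\times\F_p^d$, let $U_1\times0=U\cap(\F_p^d\times0)$, and let $U_2$ be the second projection of $U$. The space $\sum_i(L_i\oplus L_i)U$ contains $(\sum_iL_iU_1)\times0$ and projects onto $\sum_iL_iU_2$. Its dimension is therefore at least $\dim U_1+\dim U_2=\dim U$.
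\end{proof}

\begin{corollary}\label{cor:digits}
Assume \eqref{eq:A}. Let $X_1,\dots,X_k$ be independent copies of a random vector $X\in\Q^n$, and let $Z=\sum_iL_iX_i$. For rational $m>0$, put
\[
g(m)=\Ent(Z\bmod m\Z^n)-\Ent(X\bmod m\Z^n).
\]
Then $0\leq g(m)\leq g(\ell m)$ for every positive integer $\ell$.
\end{corollary}

\begin{proof}
For the second inequality, we may assume $\ell=p$ is prime. Let $W_i=X_i\bmod m\Z^n$. Fix a representative $r(w)$ of each coset $w$, write $X_i=r(W_i)+m\xi_i$ with $\xi_i\in\Z^n$, and let $Y_i=\xi_i\bmod p$. The $W_i$ determine $Z\bmod m\Z^n$. Once they are known, $Z\bmod pm\Z^n$ carries the same information as $\sum_iL_iY_i$. By Theorem \ref{thm:entropy},
\begin{align*}
\Ent(Z\bmod pm\Z^n\mid Z\bmod m\Z^n)&\geq\Ent\Big(\sum_iL_iY_i\Bigm|W_1,\dots,W_k\Big)\\
&\geq\Ent(Y_1\mid W_1)=\Ent(X\bmod pm\Z^n\mid X\bmod m\Z^n).
\end{align*}
This says that $g(pm)\geq g(m)$. Finally, for a suitable $\ell$ both $X$ and $Z$ take values in $(m/\ell)\Z^n$, so $g(m)\geq g(m/\ell)=0$.
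\end{proof}

\section{Compression Inequality}

Let $\pi_j$ be the projection of $\Q^n$ which deletes the $j$th coordinate. The next lemma is known. The method comes from \cite{BL} and \cite{GT}, and versions of the statement appear in \cite{CL1} and \cite{LJM}. We include the short proof.

\begin{lemma}\label{lem:BM}
Let $B_1,\dots,B_k,S\subset\Q^n$ be finite and nonempty, with $B_1+\dots+B_k\subset S$. Then
\[
\Big(\sum_i|B_i|^{1/n}\Big)^n\leq|S|+k^n\sum_{j=1}^n|\pi_jS|.
\]
\end{lemma}

\begin{proof}
For a finite set $B$, define $C_jB$ as follows. On each line parallel to $e_j$ which meets $B$ in $m$ points, replace those points by the points of the line with $j$th coordinate in $[m]$. This operation preserves inclusions and cardinality, and it does not increase any $|\pi_lB|$. Since nonempty finite subsets of $\Q$ satisfy $|I+J|\geq|I|+|J|-1$, we also have $C_jB+C_jB'\subset C_j(B+B')$. If every section of $B$ parallel to $e_l$ is an initial segment of $\Z_{\geq0}$, the same is true of $C_jB$.

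After applying $C_1,\dots,C_n$ to all the sets, we may therefore assume that they are downward closed subsets of $\Z_{\geq0}^n$. The Brunn--Minkowski inequality for the sets $B_i+[0,1]^n$ gives
\[
\Big(\sum_i|B_i|^{1/n}\Big)^n\leq\vol(S+[0,k]^n)=|S+[k]^n|.
\]
If $z\in S+[k]^n$ has all coordinates at least $k-1$, then $z-(k-1,\dots,k-1)\in S$. The number of $z\in S+[k]^n$ with $z_j<k-1$ is at most $(k-1)k^{n-1}|\pi_jS|$. Adding these counts proves the lemma.
\end{proof}

\section{The Scales Argument}

In this section the matrices $L_1,\dots,L_k\in\Mat_n(\Z)$ satisfy \eqref{eq:A} and
\begin{equation}\label{eq:B}
\sum_{j\neq i}L_j\Q^n=\Q^n\qquad\text{for each }i.
\end{equation}
We write $\beta=(\sum_i|\det L_i|^{1/n})^n$.

\begin{proposition}\label{prop:dense}
Assume \eqref{eq:A} and \eqref{eq:B}, and let $K\geq1$. There exists $C<\infty$, depending only on $K$ and the matrices, with the following property. Let $A\subset\Q^n$ be finite and nonempty, let $S=L_1A+\dots+L_kA$, and let $N$ be a positive integer such that
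\[
|A+[N]^n|\leq K|A|,\qquad|S+[N]^n|\leq K|A|.
\]
Then $|S|\geq(\beta-C/N)|A|$.
\end{proposition}

If some digit of a random element of $A$ is uniformly distributed, we will be able to recover the determinants from Lemma \ref{lem:BM}. If a digit is only close to uniform, its defect will produce a gain at the next scale. Dichotomies between equidistribution and growth also drive the proofs in \cite{Bukh}, \cite{BS} and \cite{CL1}.

We may assume $\beta>0$. Fix an integer $D\geq2$ such that $D\Z^n\subset\sum_{j\neq i}L_j\Z^n$ for every $i$, and $D\Z^n\subset L_i\Z^n$ for every invertible $L_i$. We may assume $N\geq D$. Let $T\geq1$ be the integer with $D^T\leq N<D^{T+1}$, and put $\Lambda_t=D^t\Z^n$.

Let $X$ be uniform on $A$, let $X_1,\dots,X_k$ be independent copies of $X$, and let $Z=\sum_iL_iX_i$. Define
\begin{align*}
a_t&=n\log D-\Ent(X\bmod\Lambda_t\mid X\bmod\Lambda_{t-1}),\\
b_t&=n\log D-\Ent(Z\bmod\Lambda_t\mid Z\bmod\Lambda_{t-1}),\\
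g_t&=\Ent(Z\bmod\Lambda_t)-\Ent(X\bmod\Lambda_t).
\end{align*}
Both $a_t$ and $b_t$ lie in $[0,n\log D]$. By Corollary \ref{cor:digits},
\begin{equation}\label{eq:mono}
g_t\geq0,\qquad g_t-g_{t-1}=a_t-b_t\geq0.
\end{equation}
We need three lemmas about these quantities.

\begin{lemma}\label{lem:total}
We have $a_1+\dots+a_T\leq\log K$.
\end{lemma}

\begin{proof}
Let $\xi$ be uniform on $[D^T]^n$ and independent of $X$. Then $\Ent(X+\xi)\leq\log K+\Ent(X)$. Also,
\[
\Ent((X+\xi)\bmod\Lambda_T)=\Ent(X\bmod\Lambda_0)+nT\log D.
\]
Conditioning on $\xi$ shows that
\[
\Ent(X+\xi\mid(X+\xi)\bmod\Lambda_T)\geq\Ent(X)-\Ent(X\bmod\Lambda_T).
\]
Adding the last two displays gives $\Ent(X+\xi)\geq\Ent(X)+\sum_{t=1}^Ta_t$.
\end{proof}

\begin{lemma}\label{lem:scale}
For $1\leq t\leq T$,
\[
\frac{|S|}{|A|}+nk^nK\frac{D^t}{N}\geq\beta\exp(g_{t-1}-b_t).
\]
\end{lemma}

\begin{proof}
For a coset $w$ of $\Lambda_t$, put
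\[
v(w)=|S\cap w|+k^n\sum_j|\pi_j(S\cap w)|.
\]
The sum $\sum_w|\pi_j(S\cap w)|$ counts the cosets of $D^t\Z e_j$ which meet $S$. Each of them contains at least $N/D^t$ points of $S+[N]^n$. Hence
\begin{equation}\label{eq:vsum}
\sum_wv(w)\leq|S|+nk^nK\frac{D^t}{N}|A|.
\end{equation}

Let $I$ be the set of $i$ for which $L_i$ is invertible. Define the random sets
\[
B_i=\{L_ix:x\in A,\ L_i(x-X_i)\in\Lambda_t\}\quad(i\in I),\qquad B_i=\{L_iX_i\}\quad(i\notin I).
\]
Their sum lies in $S\cap(Z+\Lambda_t)$. By Lemma \ref{lem:BM} and the convexity of $(x_i)\mapsto\log\sum_ie^{x_i}$,
\begin{equation}\label{eq:convex}
\E\log v(Z+\Lambda_t)\geq n\log\sum_{i\in I}\exp\Big(\frac1n\E\log|B_i|\Big).
\end{equation}

For $i\in I$ we have $\Lambda_t\subset L_i^{-1}\Lambda_t\subset\Lambda_{t-1}$, and the second inclusion has index $D^n/|\det L_i|$. It follows that
\[
\Ent(X\bmod\Lambda_t\mid X\bmod L_i^{-1}\Lambda_t)\geq\log|\det L_i|-a_t.
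\]
Since $X$ is uniform on $A$,
\[
\E\log|B_i|=\Ent(X\mid X\bmod L_i^{-1}\Lambda_t)\geq\log|A|-\Ent(X\bmod\Lambda_t)+\log|\det L_i|-a_t.
\]
Insert this in \eqref{eq:convex}. By Jensen's inequality,
\[
\log\sum_wv(w)\geq\Ent(Z\bmod\Lambda_t)+\E\log v(Z+\Lambda_t)\geq\log|A|+\log\beta+g_t-a_t.
\]
Now use \eqref{eq:vsum} and the identity $g_t-a_t=g_{t-1}-b_t$.
\end{proof}

\begin{lemma}\label{lem:smooth}
For every $t$, we have $b_t\leq k^2D^{2n}a_t\sqrt{a_{t-1}+a_t}$.
\end{lemma}

\begin{proof}
Let $G=(\Z/D^2\Z)^n$ and $G_0=DG$. Write $u_J$ for the uniform measure on a subgroup $J\subset G$, and $\KL$ for relative entropy. For every probability measure $\nu$ on $G$,
\begin{equation}\label{eq:KL}
\KL(\nu\,\|\,\nu*u_J)=\Ent(\nu*u_J)-\Ent(\nu).
\end{equation}

Let $W_i=X_i\bmod\Lambda_{t-2}$. Using fixed coset representatives, write $X_i=r(W_i)+D^{t-2}\xi_i$, and let $Y_i\in G$ be the reduction of $\xi_i$. Let $\nu_i$ be the law of $Y_i$ given $W_i$, and let $\bar\nu_i=\nu_i*u_{G_0}$. The $\nu_i$ are independent random measures. Let $\nu$ be the law of $\sum_iL_iY_i$ given all the $W_i$. Then
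\begin{equation}\label{eq:means}
\E\KL(\nu_i\,\|\,\bar\nu_i)=a_t,\qquad\E\KL(\nu_i\,\|\,u_G)=a_{t-1}+a_t,\qquad\E\KL(\nu\,\|\,\nu*u_{G_0})\geq b_t.
\end{equation}
The last of these holds because conditioning on the $W_i$ can only reduce the conditional entropy in the definition of $b_t$.

By \eqref{eq:A}, $G_0=\sum_iL_iG_0$, so $u_{G_0}$ is the convolution of the measures $u_{L_iG_0}$. Convolve with these one at a time, and use \eqref{eq:KL} and the data processing inequality at each step. This gives
\begin{equation}\label{eq:subadd}
\KL(\nu\,\|\,\nu*u_{G_0})\leq\sum_i\KL(\nu\,\|\,\nu*u_{L_iG_0}).
\end{equation}

Fix $i$, and let $\rho$ be the conditional law of $\sum_{j\neq i}L_jY_j$. Writing $L_i\nu_i$ for the image measure, we have
\[
\nu=(L_i\nu_i)*\rho,\qquad\nu*u_{L_iG_0}=(L_i\bar\nu_i)*\rho.
\]
Put $\delta_j=1-|G|\min_y\nu_j(y)$, so that $\nu_j\geq(1-\delta_j)u_G$. Then
\[
\rho=(1-\delta)u_{G'}+\delta\rho',\qquad G'=\sum_{j\neq i}L_jG,
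\]
for some probability measure $\rho'$ and some $\delta\in[0,1]$ with $\delta\leq\sum_{j\neq i}\delta_j$. By the choice of $D$, we have $G'\supset G_0\supset L_iG_0$. Thus $(L_i\nu_i)*u_{G'}=(L_i\bar\nu_i)*u_{G'}$. Joint convexity of relative entropy and data processing now give
\[
\KL(\nu\,\|\,\nu*u_{L_iG_0})\leq\KL(\nu_i\,\|\,\bar\nu_i)\sum_{j\neq i}\delta_j.
\]
By Pinsker's inequality, $\delta_j\leq|G|\sqrt{\KL(\nu_j\,\|\,u_G)}$. Hence $\E\delta_j\leq D^{2n}\sqrt{a_{t-1}+a_t}$. For $j\neq i$, the variable $\delta_j$ is independent of $\nu_i$. Taking expectations in \eqref{eq:subadd} and using \eqref{eq:means} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dense}]
Write $|S|=(1-\eta)\beta|A|$, and suppose $\eta>0$. We must show that $\eta\lesssim1/N$. Put $h_t=g_t+\eta$ and $C_1=nk^nK/\beta$. Lemma \ref{lem:scale} and the inequality $e^x\geq1+x$ give
\begin{equation}\label{eq:rec}
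b_t\geq h_{t-1}-C_1D^t/N\qquad(1\leq t\leq T).
\end{equation}

Choose $\theta>0$ with $k^2D^{2n}\sqrt\theta=1/(2D+1)$. Call $t$ \emph{good} if $2\leq t\leq T$ and $a_{t-1}+a_t\leq\theta$. By Lemma \ref{lem:total}, all but at most $m=1+2\theta^{-1}\log K$ of the integers $1,\dots,T$ are good. The sequence $h_t$ is nondecreasing by \eqref{eq:mono}. For good $t$, Lemma \ref{lem:smooth} gives
\begin{equation}\label{eq:gain}
h_t-h_{t-1}=a_t-b_t\geq2Db_t.
\end{equation}

We may suppose that $\eta\geq2C_1D^{m+1}/N$. Let $j(t)\geq t-m$ be the number of good integers up to $t$. We claim that $h_t\geq\eta D^{j(t)}$ for $0\leq t\leq T$. This holds for $t=0$. If it holds for $t-1$, then
\[
h_{t-1}\geq\eta D^{t-1-m}\geq2C_1D^t/N,
\]
so \eqref{eq:rec} gives $b_t\geq h_{t-1}/2$. If $t$ is good, then $h_t\geq Dh_{t-1}$ by \eqref{eq:gain}. Otherwise $h_t\geq h_{t-1}$. This proves the claim.

At the last step we obtain
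\[
\eta D^{T-1-m}\leq h_{T-1}\leq2b_T\leq2n\log D.
\]
Since $N<D^{T+1}$, it follows that $\eta\lesssim1/N$.
\end{proof}

\section{Existence of Dense Models}

We now return to the matrices of Theorem \ref{thm:main}. Implied constants depend only on them, unless stated otherwise. We use three standard results about finite nonempty sets $A,B\subset\Q^d$; see \cite[Chapters 2, 5 and 6]{TV}.
\begin{itemize}
\item (Pl\"unnecke--Ruzsa.) If $|A+B|\leq K|A|$, then $|mB-mB|\leq K^{2m}|A|$, where $mB$ is the $m$-fold sumset.
\item (Ruzsa's covering lemma.) If $|A+B|\leq K|A|$, then $B$ is covered by at most $K$ translates of $A-A$.
\item (Freiman's theorem.) If $|A+A|\leq K|A|$, then $A$ lies in a translate of a progression
\[
\{n_1x_1+\dots+n_rx_r:n_l\in\Z,\ |n_l|\leq N_l\},
\]
where $N_l\geq1$, $r\leq C(K)$ and $N_1\cdots N_r\leq C(K)|A|$.
\end{itemize}

Let $S=L_1A+\dots+L_kA$. There is a $\Q$-linear map $\R\to\Q$ which, applied to each coordinate, is injective on $A$. It commutes with the $L_i$ and does not increase $|S|$. So we may assume $A\subset\Q^d$.

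The theorem is trivial if $\beta=0$. Otherwise we may assume that $L_1$ is invertible. Then $\beta\geq1$ and $|S|\geq|A|$, so we may assume
\begin{equation}\label{eq:small}
\beta>1,\qquad|A|\geq2,\qquad|S|\leq\beta|A|.
\end{equation}
Since $\sum_iL_i\Z^d=\Z^d$ and $\beta>1$, the matrices $L_2,\dots,L_k$ are not all zero.

Put $M_i=L_1^{-1}L_i$ and $V=\Q^d$. Let $\cA\subset\Mat_d(\Q)$ be the $\Q$-algebra generated by $M_1=I,M_2,\dots,M_k$. By irreducibility, $V$ is a simple $\cA$-module. It is also faithful. By Wedderburn's theorem, $\cA$ is a simple algebra, and every finite-dimensional $\cA$-module is a direct sum of copies of $V$.

The subspace $\sum_{j\geq2}M_jV$ is a nonzero submodule, so it equals $V$. Thus \eqref{eq:B} holds for $i=1$. It holds for $i\neq1$ because $L_1$ is invertible.

\begin{lemma}\label{lem:ring}
For any $T_1,\dots,T_s\in\cA$, we have $|T_1A+\dots+T_sA|\lesssim|A|$, where the constant may also depend on the $T_a$.
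\end{lemma}

\begin{proof}
Let $B=M_2A+\dots+M_kA$, so that $|A+B|=|S|\leq\beta|A|$. Call a matrix $T$ \emph{tame} if $TA$ is covered by $O(1)$ translates of $mB-mB$ for some $m=O(1)$. The matrices $M_2,\dots,M_k$ are tame, and so are sums and differences of tame matrices.

By the covering lemma, $B$ is covered by $O(1)$ translates of $A-A$. For $i\geq2$, the set $M_iB$ is therefore covered by $O(1)$ translates of $M_iA-M_iA\subset B-B$. Hence $M_iT$ is tame whenever $T$ is. It follows that every integer combination of nonempty words in $M_2,\dots,M_k$ is tame.

The rational span of these words is a nonzero two-sided ideal of $\cA$, so it equals $\cA$. Thus some positive integer $\ell$ makes all the matrices $\ell T_a$ tame. Multiplication by $\ell$ preserves cardinality, and the Pl\"unnecke--Ruzsa inequality finishes the proof.
\end{proof}

Let $\cO=\cA\cap\Mat_d(\Z)$, a subring which is a lattice in $\cA$. We write $|u|$ for the supremum norm of a vector and $|T|$ for the associated operator norm. Fix a positive integer $q$ for which $qL_1^{-1}$ is integral, and put $\tau=2\sum_i|qM_i|\geq2$.

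\begin{defn}
A \emph{model} consists of a finite-dimensional $\cA$-module $E$, an $\cO$-invariant lattice $\Gamma$ spanning $E$, an $\cA$-linear map $\pi:E\to V$, and a norm on $E\otimes\R$ such that $\|Tv\|\leq|T|\|v\|$ for all $T\in\cA\otimes\R$. We write $\Gamma_R=\{v\in\Gamma:\|v\|\leq R\}$.
\end{defn}

Covering a ball by smaller balls shows that $\Gamma_R$ is covered by a number of translates of $\Gamma_{R'}$ which is bounded in terms of $R/R'$ and $\dim E$.

Versions of Freiman's theorem adapted to dilates appear in \cite{KP2} and \cite{CL2}. We need one for the possibly noncommutative algebra $\cA$. The reduction of dimension in the proof is modelled on that of Bilu \cite{Bilu}.

\begin{lemma}\label{lem:model}
After translating $A$, there is a model such that $\dim E\lesssim1$, $A\subset\pi(\Gamma_1)$, $|\Gamma_1|\lesssim|A|$, and $\pi(v)\neq0$ for all nonzero $v\in\Gamma_\tau$.
\end{lemma}

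\begin{proof}
By Lemma \ref{lem:ring}, $|A+A|\lesssim|A|$. Translate $A$ into the progression given by Freiman's theorem, and set
\[
E=\cA^r,\qquad\Gamma=\cO^r,\qquad\|(T_l)_l\|=\max_l|T_l|/N_l,\qquad\pi((T_l)_l)=\sum_lT_lx_l.
\]
This is a model with $A\subset\pi(\Gamma_1)$. Let $(J_a)$ be a fixed $\Z$-basis of $\cO$. Then $\pi(\Gamma_1)\subset\sum_aJ_aP$, where $P=\{\sum_ln_lx_l:n_l\in\Z,\ |n_l|\leq CN_l\}$ and $C=O(1)$. Since $|A+P|\lesssim|A|$, the set $P$ is covered by $O(1)$ translates of $A-A$. By Lemma \ref{lem:ring}, $|\pi(\Gamma_1)|\lesssim|A|$.

Suppose a model satisfies
\begin{equation}\label{eq:inv}
\dim E\lesssim1,\qquad A\subset\pi(\Gamma_1),\qquad|\pi(\Gamma_1)|\lesssim|A|,
\end{equation}
and that $\pi(v)=0$ for some nonzero $v\in\Gamma_\tau$. Give $E'=E/\cA v$ the image lattice $\Gamma'$, the quotient norm, and the induced map $\pi'$. This is a model of smaller dimension, and $A\subset\pi'(\Gamma'_1)$.

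An element of $\Gamma'_1$ is the image of some $w\in\Gamma$ with $\|w+Tv\|\leq1$ for some $T\in\cA\otimes\R$. Choose $T'\in\cO$ with $|T-T'|\lesssim1$. Then $w+T'v\in\Gamma$ has the same image and has norm $O(1)$. Hence $\pi'(\Gamma'_1)\subset\pi(\Gamma_R)$ with $R=O(1)$, and the new model satisfies \eqref{eq:inv}.

After $O(1)$ such steps, no nonzero $v\in\Gamma_\tau$ has $\pi(v)=0$. As $\tau\geq2$, the map $\pi$ is then injective on $\Gamma_1$, so $|\Gamma_1|\lesssim|A|$.
\end{proof}

Fix this model, and let $\tilde A\subset\Gamma_1$ be the set which $\pi$ maps bijectively onto $A$. The set $\sum_iqM_i\tilde A$ lies in $\Gamma_{\tau/2}$, where $\pi$ is injective. Therefore
\begin{equation}\label{eq:lift}
|M_1\tilde A+\dots+M_k\tilde A|=|S|.
\end{equation}

\begin{lemma}\label{lem:transfer}
Let $m\in\{1,2\}$, and let $\psi:V^m\to E$ be injective and $\cA$-linear, with $\psi(\Z^{dm})\subset\Gamma$. Suppose that $N$ is a positive integer and $\|\psi(u)\|\lesssim|u|/N$ for all $u$. Then
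\[
|S|\geq(\beta^m-O(1/N))|A|.
\]
\end{lemma}

\begin{proof}
Write $E=\psi(V^m)\oplus E'$ as a module, where $E'$ is a sum of copies of $V$. The $\cA$-linear maps $\rho:E\to V^m$ with $\rho\psi=\mathrm{id}$ form an affine space over $\Q$. For each nonzero $w\in E$, some such map has $\rho(w)\neq0$. An affine space over $\Q$ is not a finite union of proper affine subspaces, so we may choose $\rho$ to be injective on $\tilde A$.

Let $n=dm$, and let each $L_i$ act diagonally on $V^m=\Q^n$. Put $A'=\rho(\tilde A)$ and $S'=\sum_iL_iA'$. Then $|A'|=|A|$, and $|S'|\leq|S|$ by \eqref{eq:lift}. Moreover,
\[
A'+[N]^n=\rho\big(\tilde A+\psi([N]^n)\big),\qquad qL_1^{-1}(S'+[N]^n)=\rho\Big(\sum_iqM_i\tilde A+\psi(qL_1^{-1}[N]^n)\Big).
\]
Both sets lie in $\rho(\Gamma_R)$ for some $R=O(1)$, so both have size $O(|A|)$. The diagonal matrices satisfy \eqref{eq:B}, and they satisfy \eqref{eq:A} by Lemma \ref{lem:coprime}. Their Brunn--Minkowski constant in dimension $n$ is $\beta^m$. Proposition \ref{prop:dense} applied to $A'$ gives the result.
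\end{proof}

We can now finish the proof. Either the model is essentially a $d$-dimensional cube, or it contains a cube of dimension $2d$ and the sumset is too large for \eqref{eq:small}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
As a left module, $\cA$ is a sum of copies of $V$. Fix finitely many $\cA$-linear maps $\iota:V\to\cA$ whose images span $\cA$, scaled so that $\iota(\Z^d)\subset\cO$. For $v\in\Gamma$, define $\psi_{\iota,v}(u)=\iota(u)v$. This map is $\cA$-linear, it sends $\Z^d$ into $\Gamma$, and
\[
\|\psi_{\iota,v}(u)\|\lesssim|u|\,\|v\|.
\]
Since $V$ is simple, it is zero or injective. As $\iota$ varies, the images span $\cA v$, which contains $v$.

Let $v_1$ be a shortest nonzero vector of $\Gamma$, and let $\lambda=\|v_1\|$. Since $|A|\geq2$, we have $\lambda\leq1$. Choose $\iota$ so that $\psi_1=\psi_{\iota,v_1}$ is injective. Let $N_0$ be a large positive integer.

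Suppose some $v_2\in\Gamma_{1/N_0}$ lies outside $\psi_1(V)$. Then $\lambda\leq1/N_0$, and some $\psi_2=\psi_{\iota',v_2}$ has image not contained in $\psi_1(V)$. Both images are simple modules, so they intersect trivially. Apply Lemma \ref{lem:transfer} to $\psi(u_1,u_2)=\psi_1(u_1)+\psi_2(u_2)$ with $N=N_0$. It gives
\[
|S|\geq(\beta^2-C/N_0)|A|,
\]
where $C$ does not depend on $N_0$. Fix $N_0>C/(\beta^2-\beta)$. Then this contradicts \eqref{eq:small}.

Thus $\Gamma_{1/N_0}\subset\psi_1(V)$. This set is $\lambda$-separated and lies in the unit ball of a $d$-dimensional normed space, so it has at most $(3/\lambda)^d$ elements. Since $O(1)$ of its translates cover $\Gamma_1$, we get $|A|\lesssim\lambda^{-d}$. Apply Lemma \ref{lem:transfer} to $\psi_1$ with $N=\lfloor1/\lambda\rfloor\gtrsim|A|^{1/d}$. We conclude that
\[
|S|\geq\beta|A|-O(|A|^{1-1/d}).\qedhere
\]
\end{proof}

\section{Sharpness and Algebraic Dilates}

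The following example, of a kind noted in \cite{CL1}, shows that the error term in Theorem \ref{thm:main} cannot be improved in any dimension.

\begin{example}
Let $L_1=I$, let $L_2$ permute the coordinates cyclically, and let $L_3$ change the sign of the first coordinate. These matrices are coprime because $\det L_1=1$. They are irreducible because $L_1=I$ and they generate $\Mat_d(\Q)$. Here $\beta=3^d$, and for $A=[N]^d$,
\[
|L_1A+L_2A+L_3A|=(3N-2)^d=3^d|A|-(2d\,3^{d-1}+o(1))|A|^{1-1/d}.
\]
\end{example}

We end with a consequence for sets of real numbers. The constant below is optimal, and it was obtained with weaker error terms in \cite{KP1} for $\lambda=\sqrt2$ and in \cite{CL1} in general.

\begin{corollary}
Let $p$ and $q$ be coprime positive integers, and suppose that $\lambda=(p/q)^{1/d}$ has degree $d$ over $\Q$. There exists $C<\infty$ such that every finite $A\subset\R$ satisfies
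\[
|A+\lambda\cdot A|\geq(p^{1/d}+q^{1/d})^d|A|-C|A|^{1-1/d}.
\]
\end{corollary}

\begin{proof}
After applying a $\Q(\lambda)$-linear map $\R\to\Q(\lambda)$ which is injective on $A$, we may assume $A\subset\Q(\lambda)$. Identify $\Q(\lambda)$ with $\Q^d$ using the basis $1,\lambda,\dots,\lambda^{d-1}$. Let $L_1=\operatorname{diag}(q,1,\dots,1)$, and define $L_2$ by $L_2e_j=e_{j+1}$ for $j<d$ and $L_2e_d=pe_1$.

Then $L_1^{-1}L_2$ is multiplication by $\lambda$. So the pair is irreducible, and $|L_1A+L_2A|=|A+\lambda\cdot A|$. If $PL_1Q$ and $PL_2Q$ are integral, then $q\det P\det Q$ and $p\det P\det Q$ are integers, and hence so is $\det P\det Q$. The pair is therefore coprime, and Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
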